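\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fs}{\mathcal{F}^{s}}
\newcommand{\Fu}{\mathcal{F}^{u}}
\newcommand{\Ws}{\mathcal{W}^{s}}
\newcommand{\Wu}{\mathcal{W}^{u}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Hyperbolic models from transverse measures]{Hyperbolic models of topologically Anosov flows from transverse measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

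\begin{document}

\begin{abstract}
We give a short proof of Shannon's theorem: up to orbital equivalence, a transitive topologically Anosov flow in dimension three is a smooth Anosov flow with an ergodic invariant volume. The method also gives smooth Anosov models for non-transitive flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

A continuous flow without fixed points on a closed $3$-manifold is \emph{topologically Anosov} when it is expansive and the stable and unstable sets of its orbits form two non-singular foliations. Smooth Anosov flows have these properties. So do the flows produced from them by Fried's surgery \cite{Fried}, although the surgery supplies no hyperbolic splitting. A \emph{hyperbolic model} of a flow is a $C^\infty$ Anosov flow orbitally equivalent to it.

\begin{question}[\cite{Shannon}]\label{question}
Does every topologically Anosov flow in dimension three have a hyperbolic model?
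\end{question}

Shannon gave the answer for \emph{transitive} flows, those with a dense orbit. Our aim is a simpler proof of his theorem.

\begin{thmA}[Shannon \cite{Shannon}]
Let $\phi$ be a transitive topologically Anosov flow on a closed $3$-manifold. Then $\phi$ is orbitally equivalent to a $C^\infty$ Anosov flow that preserves a $C^\infty$ volume form and is ergodic with respect to it.
\end{thmA}

We make no orientability assumption. On a non-orientable manifold, a volume form means a positive density.

The proof in \cite{Shannon} starts from a Birkhoff section, given by theorems of Fried and Brunella \cite{Fried,Brunella}. A second flow is built by surgery near the boundary of the section and is shown to be hyperbolic by cone estimates. It must then be identified with the first flow. This takes the rigidity of pseudo-Anosov maps and an analysis at the boundary orbits; as is remarked in \cite{Shannon}, the theory of orbit spaces offers another way to make the identification. Agol and Tsang \cite{AgolTsang} use the surgery technique for pseudo-Anosov flows.

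Here we keep the orbits of $\phi$ and change only the coordinates and the speed, until $\phi$ itself is a $C^1$ Anosov flow. There is then no second flow to identify. Birkhoff sections, pseudo-Anosov maps, surgery and cone fields play no role, and neither do Markov partitions or orbit spaces. One more short section removes the transitivity hypothesis and answers Question~\ref{question}. The non-transitive case is recorded as open in \cite{BeguinIakovoglou}.

\begin{thmB}
Every topologically Anosov flow on a closed $3$-manifold has a hyperbolic model.
\end{thmB}

\subsubsection*{Transverse measures and smooth structures}
A measure on an interval, with full support and no atoms, defines a coordinate. Suppose that the transversals to a foliation of codimension one carry such measures, and that holonomy multiplies them by positive continuous functions. Then holonomy is $C^1$ in the corresponding coordinates. It is therefore enough to find transverse measures, for the two invariant foliations, that the flow expands and contracts.

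\medskip\noindent\textbf{Sketch of proof of Theorem A:}
\begin{enumerate}[(i)]
\item Expansivity gives a time change in which orbit segments that stay close have almost equal durations, however long they are. This time change has strong stable and unstable foliations.
\item These foliations are one-dimensional, so they have invariant transverse measures. A fixed point theorem selects measures that the flow rescales exponentially.
\item In the resulting coordinates, and after a second time change, the flow is $C^1$, hyperbolic, and preserves a continuous volume. We smooth it by convolution and apply structural stability.
\end{enumerate}

\subsubsection*{Origin of the ideas}
For smooth flows the measures in (ii) are those of Margulis \cite{Margulis}, who also obtained them as a fixed point; see \cite{Plante,BowenMarcus} for the viewpoint of transverse measures. Cawley \cite{Cawley} built smooth structures from such measures. The closest earlier work is that of Asaoka \cite{Asaoka}, who used them, with Hart's smoothing theorem \cite{Hart}, to give an invariant volume to a transitive codimension one flow that is \emph{already} smooth and Anosov. Step (iii) follows his outline, which is also used in \cite{Marty,GuShi}. To our recollection, the idea of reparametrizing a topologically Anosov flow to obtain strong foliations, and then turning to Margulis measures, is discussed in Potrie's survey \cite{Potrie}, and we claim no priority for it. Our use of Frink's lemma in (i) imitates the construction of hyperbolic metrics for expansive homeomorphisms \cite{Reddy,Fathi}. None of the results mentioned in this paragraph is assumed below: we prove what we need, starting from a flow that is merely continuous.

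\subsection*{Description of the content}
Section~\ref{s:prelim} states the results that we quote and one consequence of expansivity. Steps (i), (ii) and (iii) occupy Sections~\ref{s:time}, \ref{s:measures} and~\ref{s:models}. Section~\ref{s:general} proves Theorem B and is not needed for Theorem A.

\section{Preliminaries.}\label{s:prelim}

\subsection{Flows and time changes.}
Throughout, $\phi$ is a continuous flow without fixed points on a closed connected $3$-manifold $M$ with a distance $d$. An \emph{orbital equivalence} is a homeomorphism that carries oriented orbits to oriented orbits. For a continuous function $g$ on $M$ we write
\[
S_tg(p)=\int_0^t g(\phi_sp)\,ds .
\]
A \emph{primitive} of $g$ on an open set is a continuous function whose derivative along the flow is $g$. If $g>0$, the \emph{time change of $\phi$ by $g$} is the flow $\psi$ defined by $\psi_{S_tg(p)}(p)=\phi_t(p)$. The identity is an orbital equivalence between $\phi$ and $\psi$.

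Since $\phi$ has no fixed point, there is $r_0>0$ smaller than all its periods. By compactness,
\begin{equation}\label{e:short}
|r_n|\le r_0\ \text{ and }\ d(\phi_{r_n}p_n,p_n)\to0\quad\Longrightarrow\quad r_n\to0 .
\end{equation}

\subsection{Topologically Anosov flows.}
A \emph{reparametrization} is an increasing homeomorphism of $\R$ fixing $0$. The flow is \emph{expansive} if to each $\eta>0$ there corresponds $\alpha(\eta)>0$ with the following property: if $d(\phi_tp,\phi_{h(t)}q)\le\alpha(\eta)$ for all $t\in\R$ and some reparametrization $h$, then $q=\phi_sp$ with $|s|\le\eta$.

Inaba and Matsumoto \cite{InabaMatsumoto} and Paternain \cite{Paternain} proved that the local stable and unstable sets of an expansive flow on $M$ fit together into two transverse foliations $\Fs$ and $\Fu$, possibly singular along some periodic orbits. As in \cite{Shannon}, we call $\phi$ \emph{topologically Anosov} if it is expansive and there are no singular orbits. We assume this from now on.

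A \emph{box} is an open set $U\subset M$ with coordinates $(x,y,z)$, ranging over a product of open intervals centred at $0$, such that the flow is translation in $z$, the sets $\{x=\text{const}\}$ are plaques of $\Fs$, and the sets $\{y=\text{const}\}$ are plaques of $\Fu$. A change of coordinates between boxes has locally the form
\begin{equation}\label{e:change}
(x,y,z)\longmapsto\bigl(a(x),\,b(y),\,z+\tau(x,y)\bigr).
\end{equation}
In the absence of singular orbits the theorem just quoted says the following.

\begin{thm}[\cite{InabaMatsumoto,Paternain}]\label{t:boxes}
For every $\delta>0$, each point of $M$ lies in a box with this property: if $p,q$ are on one stable (resp.\ unstable) plaque, there is a reparametrization $h$ such that $d(\phi_tp,\phi_{h(t)}q)\le\delta$ for all $t\ge0$ (resp.\ $t\le0$).
\end{thm}

The next lemma, of a kind familiar since \cite{BowenWalters}, says that orbit segments that stay close are very close far from their ends.

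\begin{lem}\label{l:tight}
Given $\eta>0$, there are $\delta>0$ and a non-increasing function $\omega:[0,\infty)\to(0,\eta]$ tending to $0$ with the following property. Let $I$ be $[0,\infty)$ or $[-n,n]$, $n\in\mathbb N$, and let $h$ be a reparametrization with $d(\phi_tp,\phi_{h(t)}q)\le\delta$ on $I$. Then there is an increasing piecewise affine $\bar h:I\to\R$, with $\bar h=h$ on $\partial I$ and $|\bar h(0)|\le\eta$, such that
\[
\max\bigl\{d(\phi_tp,\phi_{\bar h(t)}q),\ |\log\bar h'(t)|\bigr\}\le\omega\bigl(\dist(t,\partial I)\bigr)\qquad(t\in I).
\]
\end{lem}

\begin{proof}
We begin with a remark. Suppose that $d(\phi_jp,\phi_{s_j}q)\le\kappa$ for $j=k,k+1$, and that $|s_{k+1}-s_k-1|\le r_0$. Both $\phi_{s_k+1}q$ and $\phi_{s_{k+1}}q$ are close to $\phi_{k+1}p$. So by \eqref{e:short}, the affine function on $[k,k+1]$ with end values $s_k,s_{k+1}$ has slope $1+o(1)$ and keeps the two orbits at distance $o(1)$, uniformly as $\kappa\to0$.

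Assume $3\eta\le r_0$. For an integer $k$ with $[k,k+1]\subset I$ and $0\le t\le1$, the points $\phi_{h(k+t)}q$ and $\phi_{h(k)+t}q$ are both close to $\phi_{k+t}p$. If $\delta$ is small, \eqref{e:short} shows that the continuous function $h(k+t)-h(k)-t$ never takes the values $\pm\eta$. Hence $|h(k+1)-h(k)-1|\le\eta$. By the remark, for small $\delta$ the affine interpolation $\hat h$ of the values $h(k)$ is $2$-bi-Lipschitz and keeps the orbits $\alpha(\eta)$-close.

For an integer $k\in I$, let $s_k$ minimize $d(\phi_kp,\phi_sq)$ over $|s-h(k)|\le\eta$. The minimum is at most $\delta$. It tends to $0$ as $\dist(k,\partial I)\to\infty$, uniformly in all the data. Otherwise, recentring at $k$ and applying the Arzel\`a--Ascoli theorem to the functions $\hat h$, we would get two points that contradict expansivity. Reset $s_k=h(k)$ for $k\in\partial I$. Since $|s_{k+1}-s_k-1|\le3\eta$, the remark shows that, for small $\delta$, the affine interpolation $\bar h$ of the values $s_k$ is as required.
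\end{proof}

Fix $\eta_0>0$ such that $d(\phi_{r_0}p,p)>3\eta_0$ for all $p$, and let $\delta_0,\omega_0$ be given by the lemma for $\eta_0$. We use only boxes that satisfy Theorem~\ref{t:boxes} for $\delta_0$. For $p,q$ on one stable plaque there is then a reparametrization $h$ with
\begin{equation}\label{e:contract}
\max\bigl\{d(\phi_tp,\phi_{h(t)}q),\ |\log h'(t)|\bigr\}\le\omega_0(t)\le\eta_0\qquad(t\ge0).
\end{equation}
We arrange the same for unstable plaques and the reversed flow.

\subsection{Classical results.}
Besides Theorem~\ref{t:boxes} and the Schauder--Tychonoff fixed point theorem, we quote the following facts.

\begin{enumerate}[(F1)]
\item \emph{Frink's lemma} \cite[Ch.~6, Lemma~12]{Kelley}. Let $E_0=K\times K,E_1,E_2,\dots$ be reflexive symmetric relations on a set $K$, with $E_{n+1}\circ E_{n+1}\circ E_{n+1}\subset E_n$. There is a pseudometric $D$ on $K$ with $E_n\subset\{D<2^{-n}\}\subset E_{n-1}$ for $n\ge1$.
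\item A $C^1$ manifold has a compatible $C^\infty$ structure (Whitney, see \cite[Ch.~2]{Hirsch}).
\item A non-singular $C^1$ vector field $X$ on a closed manifold $N$ is Anosov if $TN/\R X$ is the sum of two continuous invariant subbundles, one exponentially contracted and the other exponentially expanded by the flow \cite[Prop.~1.1]{Doering}.
\item Every vector field sufficiently $C^1$-close to a $C^1$ Anosov vector field is Anosov and orbitally equivalent to it \cite{Anosov,Robinson}.
\item A $C^\infty$ Anosov flow on a closed connected manifold is ergodic for any invariant smooth volume \cite{Anosov}.
\end{enumerate}

\section{Time changes and strong foliations.}\label{s:time}

Let $I$ be an interval containing $0$. We say that $q$ \emph{$\eps$-follows $p$ on $I$ by $h$} if $h:I\to\R$ is increasing and $e^\eps$-bi-Lipschitz, $h(0)=0$, and $d(\phi_tp,\phi_{h(t)}q)\le\eps$ on $I$. The following definition adapts a condition of Walters \cite{Walters}.

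\begin{defn}
A continuous $g:M\to\R$ is a \emph{Walters function} if for every $\kappa>0$ there is $\delta>0$ such that, for all $T>0$,
\[
q\ \text{$\delta$-follows $p$ on $[0,T]$ by $h$}\quad\Longrightarrow\quad|S_Tg(p)-S_{h(T)}g(q)|\le\kappa .
\]
A \emph{bump} is a function equal to $f(x,y)\beta(z)$ in some box and to $0$ outside it, where $f,\beta\ge0$ are continuous with compact support and $\int\beta=1$.
\end{defn}

Walters functions form a vector space, which need not contain the constants.

\begin{prop}\label{p:walters}
For every $p_0\in M$ there are Walters bumps, with arbitrarily small support, that are positive at $p_0$. Hence some finite sum of bumps is a positive Walters function.
\end{prop}

\subsection{Proof of Proposition \ref{p:walters}.}
Take a small box centred at $p_0$, in which $z$ ranges over $(-r,r)$. Let $K$ be a compact neighbourhood of $p_0$ in the section $\{z=0\}$.

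\begin{lem}\label{l:metric}
There are constants $\eps,C>0$ and $\gamma>1$, and a metric $D$ defining the topology of $K$, such that $D(p,q)\le CT^{-\gamma}$ whenever $p,q\in K$ and $q$ $\eps$-follows $p$ on $[-T,T]$.
\end{lem}

\begin{proof}
Let $V(\eps,T)\subset K\times K$ be the set of such pairs. It is a neighbourhood of the diagonal. Apply Lemma~\ref{l:tight} with $\eta=r/2$, and fix $\eps\le\min\{\delta,1/10\}$. For every $\eps'>0$ there is $T'$ such that
\begin{equation}\label{e:improve}
V(\eps,T+T')\subset V(\eps',T)\qquad\text{for all }T\ge0 .
\end{equation}
Indeed, consider the function $\bar h$ on $[-n,n]$, where $n=\lfloor T+T'\rfloor$. The point $\phi_{\bar h(0)}q$ has height $\bar h(0)$ in the box and is $\omega(n)$-close to $p\in K$. So $\bar h(0)\to0$ uniformly as $T'\to\infty$, and $\bar h-\bar h(0)$ proves \eqref{e:improve}. In particular the sets $V(\eps,T)$ form a basis of neighbourhoods of the diagonal.

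Composing and inverting the functions $h$ gives the inclusions of relations
\[
V(\eps/3,e^\eps T)^3\subset V(\eps,T),\qquad V(\eps,e^\eps T)^{-1}\subset V(\eps,T).
\]
Put $V_n=V(\eps,(3/2)^nT_0)$. As $e^\eps<3/2$, these inclusions and \eqref{e:improve} give $V_{n+1}^3\subset V_n$ and $V_{n+1}\subset V_n^{-1}$ if $T_0$ is large. Apply (F1) to $E_n=V_n\cap V_n^{-1}$, $n\ge1$. We get a metric $D$ that defines the topology of $K$ and is less than $2^{-n}$ on $V_{n+1}$. The lemma follows with $\gamma=\log2/\log(3/2)$.
\end{proof}

Let $f=\max\{0,c-D(\cdot,p_0)\}$, with $c>0$ so small that $\supp f$ is interior to $K$. Let $g=f\beta$ be a bump with $\beta(0)>0$. We check that $g$ is a Walters function.

Suppose that $q$ $\delta$-follows $p$ on $[0,T]$ by $h$. Below, $o(1)$ refers to $\delta\to0$ and is uniform in $p,q,h,T$. Extend $h$ with slope one, so that $q$ $o(1)$-follows $p$ on $[-2r,T+2r]$. Whenever one of these two orbit segments crosses $\supp f$, the other orbit crosses $K$ nearby. This gives pairs of $o(1)$-close points $p_k=\phi_{t_k}p$ and $q_k=\phi_{t'_k}q$ of $K$, with $t'_k=h(t_k)+o(1)$. Successive crossings of $K$ are at least $2r$ apart in time, so the pairing is one-to-one, and
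\[
S_Tg(p)-S_{h(T)}g(q)=\sum_k\Bigl(f(p_k)\int_{-t_k}^{T-t_k}\beta\;-\;f(q_k)\int_{-t'_k}^{h(T)-t'_k}\beta\Bigr).
\]
Each term is $o(1)$. Put $T_k=\min\{t_k,T-t_k\}$. If $T_k\ge2r$ and $\delta$ is small, both integrals equal $1$, and $q_k$ $\eps$-follows $p_k$ on $[-T_k,T_k]$ by $t\mapsto h(t_k+t)-h(t_k)$. The $k$-th term is then at most $CT_k^{-\gamma}$ in absolute value. Since $\gamma>1$, there is $L$, independent of $T$ and $\delta$, such that the terms with $T_k\ge L$ contribute at most $\kappa/2$. The other terms are bounded in number, so they contribute at most $\kappa/2$ when $\delta$ is small. \qed

\subsection{Strong foliations.}

\begin{prop}\label{p:theta}
Let $g$ be a Walters function. In each box $U$ there is a primitive $\theta^s_U$ of $g$, depending linearly on $g$, such that
\begin{equation}\label{e:theta}
\theta^s_U(q)-\theta^s_U(p)=\lim_{T\to\infty}\bigl(S_Tg(p)-S_{h(T)}g(q)\bigr)
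\end{equation}
whenever $p,q$ lie on one stable plaque and $h$ satisfies \eqref{e:contract}. In particular, on the overlap of two boxes, $\theta^s_U-\theta^s_{U'}$ is locally a function of $x$ alone.
\end{prop}

\begin{proof}
The point $\phi_{h(T)}q$ $\omega_0(T)$-follows $\phi_Tp$ on $[0,\infty)$. The Walters property and Cauchy's criterion show that the limit exists, uniformly in $p,q,h$. Call it $\Delta(p,q)$.

Let $h_1$ be any reparametrization for which $d(\phi_tp,\phi_{h_1(t)}q)$, $t\geq 0$, is at most $2\eta_0$ and tends to $0$. By the choice of $\eta_0$, the difference $h-h_1$ never reaches $\pm r_0$ on $[0,\infty)$. By \eqref{e:short} it tends to $0$, so $h_1$ gives the same limit as $h$. We use this three times. Composing reparametrizations gives $\Delta(p,q)+\Delta(q,q')=\Delta(p,q')$. Taking $h_1(t)=t-s$ for $t\ge1$ gives $\Delta(p,\phi_sp)=S_sg(p)$ for small $s$. Taking for $h_1$ a locally uniform limit of functions satisfying \eqref{e:contract}, which are equi-Lipschitz, shows that $\Delta$ is continuous. Now set $\theta^s_U(x,y,z)=\Delta\bigl((x,0,0),(x,y,z)\bigr)$.
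\end{proof}

Symmetrically, $g$ has primitives $\theta^u_U$ whose differences are locally functions of $y$ alone. We usually omit the index $U$.

Suppose that $g>0$, and let $\psi$ be the time change by $g$. Then $(x,y,\theta^s)$ and $(x,y,\theta^u)$ are local coordinates in which $\psi$ is translation in the last variable. The curves on which $x$ and $\theta^s$ are constant define a $\psi$-invariant foliation $\Ws$ of dimension one, the \emph{strong stable foliation}. Each leaf of $\Fs$ is swept out under $\psi$ by any strong stable leaf that it contains. The curves on which $y$ and $\theta^u$ are constant define the \emph{strong unstable foliation} $\Wu$.

\section{Conformal transverse measures.}\label{s:measures}

\begin{defn}
Let $g$ be a Walters function and $B$ an open union of stable leaves. A \emph{$g$-conformal measure on $B$} is a family of Radon measures $\mu_U$ on the sets $x(U\cap B)$, one for each box, such that locally on overlaps
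\begin{equation}\label{e:conformal}
e^{\theta^s_U}\,d\mu_U=e^{\theta^s_{U'}}\,d\mu_{U'} .
\end{equation}
It is \emph{non-degenerate} if the measures $\mu_U$ have full support and no atoms.
\end{defn}

The expression \eqref{e:conformal} defines a measure $\ell$ on each arc in $B$ transverse to $\Fs$, that is, on which $x$ is locally injective. Since $\theta^s$ is a primitive of $g$, we have:
\begin{equation}\label{e:scale}
\text{pushing a transverse arc along orbit segments multiplies $\ell$ by }\exp\textstyle\int g,
\end{equation}
where at each point the integral is taken over the segment travelled by that point.

Call $B$ a \emph{basin} if it is an open union of stable leaves, each of them dense in $B$, and if it contains a non-empty compact union $\Lambda$ of unstable leaves. For Theorem A the only case needed is $B=\Lambda=M$.

\begin{lem}\label{l:minimal}
If $\phi$ is transitive, then $M$ is a basin.
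\end{lem}

\begin{proof}
The unstable leaves that meet a given stable leaf $L$ fill a non-empty open set. By transitivity and Baire's theorem, this set contains a point whose $\alpha$-limit set is $M$. The backward orbit of that point is asymptotic to $L$, so $L$ is dense.
\end{proof}

\begin{prop}\label{p:measure}
Let $g$ be a positive Walters function and $B$ a basin. For some $\lambda>0$ there is a non-degenerate $\lambda g$-conformal measure on $B$.
\end{prop}

\begin{proof}
Let $\psi,\theta^s,\Ws,\Wu$ be associated with $g$. We consider the holonomy invariant transverse Radon measures $\nu$ of $\Ws|_B$. In a product chart $(x,y,\theta^s)$, such a $\nu$ is a measure in the variables $(x,\theta^s)$.

\smallskip\noindent\emph{Step 1: A compact convex set.}
Each stable leaf in $B$ enters a box that meets $\Lambda$, and so meets $\Lambda$. As $\Lambda$ is invariant, each strong stable leaf in $B$ also meets $\Lambda$. Covering $\Lambda$ by finitely many charts, we find a transversal to $\Ws|_B$ and a compactly supported continuous function $\chi\ge0$ on it such that every leaf of $\Ws|_B$ meets $\{\chi>1\}$. Any compact piece of a transversal is covered by finitely many open sets that holonomy carries into $\{\chi>1\}$. Its $\nu$-measure is therefore at most a constant times $\nu(\chi)$. Thus $\nu(\chi)>0$ for $\nu\neq0$, and the convex set $\mathcal P=\{\nu:\nu(\chi)=1\}$ is compact in the vague topology.

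To see that $\mathcal P\ne\emptyset$, exhaust one leaf by increasing compact connected subsets $\sigma_n$, and let $\nu_n$ count intersections with $\sigma_n$. In a chart, $\sigma_n$ is a union of whole plaques, apart from at most two. So a given holonomy map changes $\nu_n$ by a mass bounded independently of $n$. If $\nu_n(\chi)\to\infty$, a subsequence of $\nu_n/\nu_n(\chi)$ converges to an element of $\mathcal P$. Otherwise the counting measure of the whole leaf, which is invariant, is locally finite, and a multiple of it lies in $\mathcal P$.

\smallskip\noindent\emph{Step 2: A fixed point.}
The flow $\psi$ acts on $\mathcal P$ by pull-back followed by normalization, continuously in $\nu$ and in $t$. By the Schauder--Tychonoff theorem, the fixed point sets of the maps $\psi_{2^{-n}}$ are non-empty. They are compact and nested, and a common point $\nu$ is fixed by the whole flow. Hence $\nu(\psi_tA)=e^{\lambda t}\nu(A)$ for some $\lambda\in\R$.

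In a product chart, $e^{-\lambda\theta^s}\nu$ is invariant under translations of $\theta^s$. So
\[
d\nu=e^{\lambda\theta^s}\,d\mu(x)\,d\theta^s
\]
for a Radon measure $\mu$. By holonomy invariance, the measures $\mu$ from the charts in one box $U$ piece together into a measure $\mu_U$, and the $\mu_U$ form a $\lambda g$-conformal measure. Its support is a non-empty union of stable leaves that is closed in $B$, hence is all of $B$. The associated $\ell$ satisfies $\ell(\psi_tA)=e^{\lambda t}\ell(A)$.

\smallskip\noindent\emph{Step 3: $\lambda>0$, and there are no atoms.}
By full support and compactness, strong unstable arcs in $\Lambda$ of small $\ell$-measure have uniformly small diameter. There are such arcs $\sigma$ with $\ell(\sigma)$ as small as we like, because a compact arc contains infinitely many disjoint subarcs. If $\lambda\le0$, all the arcs $\psi_t\sigma$, $t\ge0$, are small. The forward $\phi$-orbits of the endpoints of $\sigma$ then stay as close as we like, after reparametrization. So do their backward orbits, by Theorem~\ref{t:boxes}. The endpoints have different $x$-coordinates, so this contradicts expansivity. Thus $\lambda>0$.

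Finally, the function $p\mapsto\ell(\{p\})=e^{\lambda\theta^s(p)}\mu(\{x(p)\})$ is bounded on $\Lambda$ and is multiplied by $e^{\lambda t}$ under $\psi_t$. It therefore vanishes on $\Lambda$. Every stable leaf in $B$ meets $\Lambda$, so there are no atoms.
\end{proof}

For the reversed flow, a conformal measure is a family of measures $\mu^u$ in the variable $y$ such that $e^{-\theta^u}d\mu^u(y)$ does not depend on the box.

\section{Construction of the hyperbolic models.}\label{s:models}

\subsection{Proof of Theorem A.}
The theorem reduces to the following statement, which the next three subsections prove.

\begin{prop}\label{p:model}
Let $g^s,g^u$ be positive Walters functions. Suppose that $\phi$ has a non-degenerate $g^s$-conformal measure $\mu^s$ on $M$, and that the reversed flow has a non-degenerate $g^u$-conformal measure $\mu^u$ on $M$. Then $\phi$ has a hyperbolic model. If $g^s=g^u$, it has one that preserves a smooth volume form.
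\end{prop}

Let $\phi$ be transitive. Proposition~\ref{p:walters} gives a positive Walters function $g$, with primitives $\theta^s,\theta^u$. Apply Lemma~\ref{l:minimal} and Proposition~\ref{p:measure} to $\phi$ and to its reverse. We obtain the hypotheses of Proposition~\ref{p:model}, with $g^s=\lambda g$ and $g^u=\lambda'g$. By \eqref{e:change} and \eqref{e:conformal},
\[
dm=e^{\lambda\theta^s-\lambda'\theta^u}\,d\mu^s(x)\,d\mu^u(y)\,dz
\]
defines a finite non-zero measure on $M$. Since
\[
m(M)=m(\phi_1M)=\int e^{(\lambda-\lambda')S_1g}\,dm
\]
and $S_1g>0$, we have $\lambda=\lambda'$. So $\phi$ has a volume preserving hyperbolic model, which is ergodic by (F5). \qed

\subsection{A $C^1$ atlas.}
From now on $\theta^s$ is the primitive of $g^s$ and $\theta^u$ that of $g^u$. In every box, replace $x$ by $\int_0^xd\mu^s$ and $y$ by $\int_0^yd\mu^u$. These are coordinates because the measures are non-degenerate. By \eqref{e:conformal}, the maps $a,b$ in \eqref{e:change} are now $C^1$ diffeomorphisms, and
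\begin{equation}\label{e:norms}
e^{\theta^s}|dx|\qquad\text{and}\qquad e^{-\theta^u}|dy|
\end{equation}
do not depend on the box.

It remains to deal with the function $\tau$ in \eqref{e:change}. Choose finitely many bumps $k_j=f_j\beta_j$, in boxes $U_j$, such that each $f_j$ is $C^1$ in the new coordinates and $k=\sum k_j$ is positive. The function $k_j$ has two obvious primitives:
\[
f_j(x,y)\int_{-\infty}^z\beta_j\quad\text{on }U_j,\qquad\qquad 0\quad\text{on }M\setminus\supp k_j .
\]
Their domains cover $M$. Where both are defined, their difference is locally a constant multiple of $f_j(x,y)$. Near each point choose one of them for every $j$, and add. This gives local primitives $\Theta$ of $k$, any two of which differ locally by a $C^1$ function of $(x,y)$.

The charts $(x,y,\Theta)$ therefore form a $C^1$ atlas on $M$. The time change $\xi$ of $\phi$ by $k$ is translation in $\Theta$, so it is a $C^1$ map $\R\times M\to M$. Modulo the flow direction, its derivative preserves the lines $\{dy=0\}$ and $\{dx=0\}$, on which \eqref{e:norms} defines continuous norms. Along an orbit segment of $\phi$-duration $t$, these norms are multiplied by $e^{S_tg^s}$ and $e^{-S_tg^u}$. Since $g^s,g^u,k$ are positive and continuous, $\xi$ expands the first line and contracts the second exponentially.

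If $g^s=g^u$, then $\theta^s-\theta^u$ is constant along the orbits in each box. In that case $\xi$ preserves the positive continuous density $e^{\theta^s-\theta^u}|dx\,dy\,d\Theta|$.

\subsection{The smooth model.}
By (F2), this atlas is compatible with a $C^\infty$ structure. Call the resulting smooth manifold $N$, embed it in a Euclidean space, and let $\pi$ be the smooth retraction of a tubular neighbourhood onto $N$. The generator of $\xi$ may be only continuous. As in Hart's theorem \cite{Hart}, a $C^1$ conjugacy repairs this. Put
\[
G(p)=\frac1T\int_0^T\xi_t(p)\,dt,\qquad H=\pi\circ G .
\]
For small $T>0$ the map $H:N\to N$ is $C^1$-close to the identity, hence a $C^1$ diffeomorphism. Moreover
\[
\frac{d}{dt}\Big|_{t=0}H(\xi_tp)=D\pi(G(p))\cdot\frac{\xi_T(p)-p}{T}
\]
is a $C^1$ function of $p$. So the flow $H\xi_tH^{-1}$ is generated by a $C^1$ vector field $X$, which is Anosov by (F3). By (F4), any smooth vector field close enough to $X$ in the $C^1$ topology gives a hyperbolic model of $\phi$.

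\subsection{Invariant volume.}
If $g^s=g^u$, the flow of $X$ preserves a positive continuous density. The next lemma, a variant of Friedrichs' commutator estimate \cite{Friedrichs}, then completes the proof of Proposition~\ref{p:model}.

\begin{lem}
If the flow of a $C^1$ vector field $X$ on $N$ preserves a positive continuous density, then $X$ is a $C^1$ limit of smooth vector fields, each of which preserves a smooth volume form.
\end{lem}

\begin{proof}
Write the density as $\rho\,\Omega$, with $\Omega$ a smooth volume form. If $N$ is not orientable, $\Omega$ is locally a $3$-form up to sign; what follows is local and does not depend on the sign. Invariance means that $\rho\,\iota_X\Omega$ is closed in the sense of distributions. On the tubular neighbourhood, $r=\rho\circ\pi$ is then a positive continuous function, $v=\pi^*(\iota_X\Omega)$ is a $C^1$ form, and $rv$ is closed.

Let a subscript $\eps$ denote Euclidean convolution with a standard mollifier supported in the ball of radius $\eps$. Define a smooth vector field $X^\eps$ on $N$ by
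\[
\iota_{X^\eps}\Omega=\frac{(rv)_\eps}{r_\eps}\Big|_N .
\]
Since $(rv)_\eps$ is closed, $X^\eps$ preserves the smooth volume $r_\eps\Omega$. Since $v_\eps\to v$ in $C^1$ near $N$, it is enough to prove that $R/r_\eps\to0$ in $C^1$ there, where $R=(rv)_\eps-r_\eps v_\eps$.

The form $R$ does not change when constants are subtracted from $r$ and from the coefficients of $v$. To estimate it at $p$, subtract the values at $p$. On the $\eps$-ball about $p$ we then have $r=o(1)$ and $v=O(\eps)$, uniformly in $p$. Differentiating the mollifier costs a factor $O(1/\eps)$. Hence $R(p)=o(\eps)$ and $DR(p)=o(1)$. For the original function $r$, the function $r_\eps$ is bounded away from zero and $Dr_\eps=O(1/\eps)$. So $R/r_\eps\to0$ in $C^1$.
\end{proof}

\section{The non-transitive case.}\label{s:general}

Theorem B follows from Proposition~\ref{p:model} and the next statement, applied to $\phi$ and to its reverse.

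\begin{prop}\label{p:general}
For every topologically Anosov flow there are a positive Walters function $g'$ and a non-degenerate $g'$-conformal measure on $M$.
\end{prop}

We shall take the measures already constructed on basins, and make $g'$ so large away from the attractors that their mass is finite. First we prove the part of the spectral decomposition that is needed.

\begin{lem}\label{l:basins}
There are finitely many disjoint basins $B_i\supset\Lambda_i$ whose union is dense, and such that $d(\phi_tp,\Lambda_i)\to0$ as $t\to+\infty$, locally uniformly for $p\in B_i$.
\end{lem}

\begin{proof}
Let $A$ be a union of unstable leaves, and $C$ a compact set such that the stable leaf of each point of $C$ meets $A$. If a chain of stable plaques joins $p$ to $A$, then chains in the same boxes join all nearby points to $A$, because $A$ contains an unstable plaque of the last box. So chains of bounded length suffice on $C$, and \eqref{e:contract} gives
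\begin{equation}\label{e:attract}
d(\phi_tp,A)\to0\quad\text{as }t\to+\infty,\text{ uniformly for }p\in C .
\end{equation}
In particular $C\subset\overline A$ if $C$ is invariant. This last conclusion also holds with the two foliations exchanged.

Let the $\Lambda_i$ be the minimal non-empty compact unions of unstable leaves, and let $B_i$ be the union of the stable leaves that meet $\Lambda_i$. A box that meets $\Lambda_i$ lies in $B_i$, so $B_i$ is open. By \eqref{e:attract}, $\Lambda_i$ attracts $B_i$ locally uniformly. The $\Lambda_i$ are disjoint, hence so are the $B_i$. Thus a box meets at most one $\Lambda_i$, and there are finitely many of them.

Every unstable leaf has some $\Lambda_i$ in its closure, and so meets $\bigcup B_i$. Taking $C=M$ and $A=\bigcup B_i$, we see that this union is dense. Now let $L\subset B_i$ be a stable leaf. Every unstable leaf of $\Lambda_i$ is dense in $\Lambda_i$, and so meets $L$. Taking $C=\Lambda_i$ and $A=L$, we get $\Lambda_i\subset\overline L$. As $\overline L$ is a union of stable leaves, it contains $B_i$. So $B_i$ is a basin.
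\end{proof}

\begin{proof}[Proof of Proposition \ref{p:general}]
Put $B=\bigcup B_i$ and $Z=M\setminus B$. Choose a positive finite sum $g=\sum g_j$ of Walters bumps such that no support meets two of the disjoint compact sets $Z,\Lambda_1,\Lambda_2,\dots$. Let $\psi,\theta^s,\theta^u,\Wu$ be associated with $g$. Proposition~\ref{p:measure} gives numbers $\lambda_i>0$ and non-degenerate $\lambda_ig$-conformal measures $\mu_i$ on the $B_i$.

Cover $M$ by the interiors of finitely many compact sets that are products of intervals in coordinates $(x,y,\theta^u)$. Call their strong unstable plaques \emph{unit arcs}. By uniform continuity there is $n_0\ge1$ such that the image under $\psi_1$ of any unit arc is covered by $n_0$ unit arcs. Put $c=\log(2n_0)$ and
\[
g'=\sum_jc_jg_j,\qquad c_j=\begin{cases}\lambda_i&\text{if $\supp g_j$ meets $\Lambda_i$,}\\ c&\text{if $\supp g_j$ meets no $\Lambda_i$.}\end{cases}
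\]
This is a positive Walters function, equal to $\lambda_ig$ near $\Lambda_i$ and to $cg$ near $Z$. Let $\theta'$ denote its primitives from Proposition~\ref{p:theta}.

\smallskip\noindent\emph{Step 1: A measure on $B$.}
By Lemma~\ref{l:basins}, the function
\[
u(p)=\int_0^\infty(\lambda_ig-g')(\phi_tp)\,dt
\]
is finite and continuous on $B_i$. By \eqref{e:theta}, in each box $w=\lambda_i\theta^s+u-\theta'$ is a function of $x$ alone. Put $\mu'=e^w\mu_i$. Then $e^{\theta'}d\mu'=e^ue^{\lambda_i\theta^s}d\mu_i$ does not depend on the box. Doing this for every $i$, we obtain a non-degenerate $g'$-conformal measure $\mu'$ on $B$. Let $\ell$ be the associated measure on transverse arcs.

\smallskip\noindent\emph{Step 2: Its mass is finite.}
Since $Z$ is compact and invariant, it has an open neighbourhood $O$ such that $g'=cg$ on $\psi_{[0,1]}(O)$. We take $\overline O$ disjoint from the $\Lambda_i$. By \eqref{e:scale}, $\psi_1$ multiplies $\ell$ by $e^c=2n_0$ at the points of $O\cap B$. Define
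\[
C_0=M\setminus O,\qquad C_{n+1}=C_0\cup\psi_{-1}(C_n),\qquad m_n=\sup\{\ell(\sigma\cap C_n):\sigma\text{ a unit arc}\}.
\]
The sets $C_n$ increase to $B$, because $C_0$ is a neighbourhood of the $\Lambda_i$. Also $m_0<\infty$, because $C_0$ is a compact subset of $B$. For a unit arc $\sigma$, the map $\psi_1$ sends $\sigma\cap C_{n+1}\cap O$ into $\psi_1(\sigma)\cap C_n$, whose measure is at most $n_0m_n$. Hence
\[
m_{n+1}\le m_0+\tfrac12m_n .
\]
It follows that $\ell(\sigma\cap B)\le2m_0$ for every unit arc.

Extend $\mu'$ by giving no mass to $Z$. By Step 2 the extension is locally finite, so it is a $g'$-conformal measure on $M$. It has no atoms, and it has full support because $B$ is dense.
\end{proof}

\end{document}
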